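\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsubsection}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{setup}[subsubsection]{Setup}
\newtheorem{construction}[subsubsection]{Construction}
\newtheorem{question}[subsubsection]{Question}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
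\newcommand{\XX}{\mathcal{X}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\divi}{div}

\begin{document}
\title[Birational finiteness and good reduction]{On birational finiteness for threefolds with good reduction at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that smooth proper algebraic spaces of relative dimension three over $\Z$ fall into infinitely many birational classes, even within one deformation family, and that they are not birationally bounded. Shafarevich finiteness for such spaces therefore fails up to birational equivalence, over $\Q$ and with no bad primes. The examples are the integral fibers of explicit smooth proper families over affine spaces $\A^{n+1}_{\Z}$, whose birational type has $n+1$ moduli. They are small resolutions of conic bundles and are not schemes. We distinguish them by a rigidity theorem: if a complex threefold has a pencil of Ch\^atelet surfaces whose $j$-invariant has large degree, then the pencil and its $j$-invariant are birational invariants.
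\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns the number of birational types that admit a smooth proper model over $\Z$. By the theorems of Fontaine and Abrashkin \cite{Fon85,Fon93,Abr90}, the generic fiber of a smooth proper $\Z$-scheme has $h^{i,j}=0$ for $i\neq j$ and $i+j\leqslant 3$. Schr\"oer \cite{Sch23} has excluded Enriques surfaces. Since the discussion of Grothendieck and Mazur \cite[pp.~242--243]{Maz86}, varieties with good reduction at every prime have been expected to be scarce; see the introductions of \cite{BMP26,IKTT26}. We show that in dimension three they are abundant, provided that algebraic spaces are allowed.

\subsection{Finiteness and boundedness}

Shafarevich's conjecture, proved by Faltings \cite{Fal83} for curves and abelian varieties, asks for the finiteness of the set of varieties of a given type with good reduction outside a given finite set of primes. For uniruled varieties, finiteness up to isomorphism can fail: one may blow up a moving center, as in \cite{JL18}. This does not change the birational type, so the following form of the problem remains.

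\begin{question}\label{q:main}
Do the complex fibers of the smooth proper $\Z$-spaces in one deformation family lie in finitely many birational classes? Are those of a given dimension birationally bounded?
\end{question}

Both answers are positive for curves and for rationally connected surfaces. Our main results show that both are negative for rationally connected threefolds.

\begin{introthm}[Failure of birational finiteness, Theorems~\ref{thm:smooth} and~\ref{thm:distinct}]\label{introthm:finite}
For every $n\geqslant 3$ there is a smooth proper morphism of algebraic spaces
\[
\XX_n\to \A^{n+1}_{\Z}=\Spec\Z[k,m_0,\dots,m_{n-1}],
\]
whose geometric fibers are integral of dimension three, with the following properties.
\begin{enumerate}
\item Every complex fiber is rationally connected and irrational.
\item A birational class contains the fibers over at most $18$ complex points with $k\neq\pm2$.
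\item The fibers over $(k,0,\dots,0)$, for $k=3,4,5,\dots$, are pairwise non-birational over $\C$.
\end{enumerate}
\end{introthm}

Each point of $\Z^{n+1}$ gives a smooth proper algebraic space over $\Z$. The spaces in (3) are thus infinitely many threefolds over $\Z$ whose complex fibers are diffeomorphic and pairwise non-birational.

\begin{introthm}[Failure of birational boundedness, Theorem~\ref{thm:unbounded}]\label{introthm:bounded}
Let $\mathcal Y\to M$ be a projective morphism of schemes of finite type over $\C$. For all large $n$, no complex fiber of $\XX_n$ is birational to a fiber of $\mathcal Y\to M$. In particular, smooth proper algebraic spaces of relative dimension three over $\Z$ are not birationally bounded.
\end{introthm}

\begin{remark}[The role of algebraic spaces]
The spaces $\XX_n$ are small resolutions of projective schemes, but their complex fibers are not schemes; see Remark~\ref{rem:notscheme}. Algebraic spaces are the usual setting for good reduction when small resolutions are needed, as for K3 surfaces \cite{Art74,Mat15}. Here, however, the generic fiber is modified too. We do not answer Question~\ref{q:main} for smooth \emph{projective} $\Z$-schemes, which are the objects considered in \cite{Maz86,BMP26}.
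\end{remark}

\begin{remark}[The construction]
The double cover $\theta^2-s\theta+1=0$ of the $s$-line is smooth over $\Z$ and has discriminant $\Delta=s^2-4$. We take a conic bundle with Brauer class $(\Delta,fg)$ over a ruled surface. Its singular points lie over crossings of the components of $fg=0$, and these crossings collide modulo various primes. A small resolution stays smooth through every such collision. It exists \'etale locally, and it descends if the double cover has a section over the crossings. The identity \eqref{eq:key} provides this section over $\Z$, with arbitrarily many free parameters.
\end{remark}

\subsection{Rigidity of Ch\^atelet pencils}

Our threefolds are fibered over the $s$-line, and the generic fiber is a minimal conic bundle over $\PP^1_{\C(s)}$ with four singular geometric fibers. We call this structure a \emph{Ch\^atelet pencil}. The four points have a $j$-invariant in $\C(s)$, whose degree we call the \emph{degree} of the pencil.

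\begin{introthm}[Rigidity, Theorem~\ref{thm:rigidity} and Corollary~\ref{cor:invariant}]\label{introthm:rigid}
Suppose that a complex threefold has a Ch\^atelet pencil $s$ of degree greater than $132$. Then every Mori fiber space birational to it is a conic bundle $Y\to S$ with $s\in\C(S)$. Any other Ch\^atelet pencil of degree greater than $132$ generates the same field $\C(s)$ and has the same $j$-invariant.
\end{introthm}

\subsection{Comparison with earlier work}

\begin{remark}[Counterexamples to Shafarevich finiteness]
Javanpeykar--Loughran \cite{JL18} and Ito--Kanemitsu--Takamatsu--Tanaka \cite{IKTT24,IKTT26} found families of Fano varieties for which finiteness up to isomorphism fails over suitable rings of $S$-integers. The latter authors also construct Mukai varieties and a threefold $V_{22}$ over $\Z$. These varieties are geometrically rational, so in each dimension they give a single birational class over $\C$. For surfaces over $\Z$, see Bernasconi--Martin--Patakfalvi \cite{BMP26}.
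\end{remark}

\begin{remark}[Families over the affine line]
By Viehweg--Zuo \cite{VZ01}, a smooth projective family over $\A^1_{\C}$ is birationally isotrivial if its general fiber has a good minimal model. Theorem~\ref{introthm:finite} shows that smooth proper families of rationally connected threefolds behave differently.
\end{remark}

\begin{remark}[Sources of the methods]
Conic bundles whose discriminant has two parts go back to Artin--Mumford \cite{AM72}, and their presentation by symbols $(\Delta,fg)$ to Colliot-Th\'el\`ene--Ojanguren \cite{CTO89}. The local small resolution is Atiyah's \cite{Ati58}, and gluing such resolutions as algebraic spaces follows Artin \cite{Art74}.

The use of $4K_S+C$, where $C$ is the discriminant curve, is due to Sarkisov \cite{Sar81}, and that of $2K_S+C$ to Iskovskikh and Shokurov; see \cite{Isk87}. Sarkisov's rigidity theorem does not apply to our examples, since $4K_S+C$ has degree $-4$ on the fibers of $s$. We combine his inequality with a form of Kodaira's canonical bundle formula and with Iskovskikh's classification of links between surfaces \cite{Isk96}. For recent work on tetragonal conic bundles, see Prokhorov--Shokurov \cite{PS26}.
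\end{remark}

\subsection{Notation and conventions}
\begin{itemize}
\item Two integral algebraic spaces over $\C$ are \textbf{birational} if their function fields are isomorphic over $\C$.
\item A \textbf{Mori fiber space} is a contraction $Y\to S$ of normal projective varieties with $\dim S<\dim Y$, where $Y$ is $\Q$-factorial and terminal, $\rho(Y/S)=1$, and $-K_Y$ is ample over $S$.
\item In \S\S\ref{sec:conics}--\ref{sec:families}, `smooth' means smooth over the base ring $\Lambda$, unless another base is named.
\end{itemize}

\section{Conic bundles attached to a double cover}\label{sec:conics}

In this section we write down integral models of norm equations, and we give a criterion for resolving them.

\subsection{Norm data}

\begin{setup}\label{setup:base}
Let $\Lambda$ be a Noetherian ring. Let $B\to\PP^1_\Lambda$ be the Hirzebruch surface with bihomogeneous coordinates $(s,t;u,v)$ of degrees
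\[
\deg s=\deg t=(1,0),\qquad \deg u=(0,1),\qquad \deg v=(2,1).
\]
Twists by $(i)$ refer to the pullback of $\OO_{\PP^1}(i)$. Put $\Delta=s^2-4t^2$, and let $B^\circ\subset B$ be the open subscheme where $\Delta$ is invertible.

Let $B'\to B$ be the double cover $\theta^2-s\theta+t^2=0$. It is \'etale over $B^\circ$. A bar denotes its involution. Set $\delta=\theta-\bar\theta$, so that $\delta^2=\Delta$.
\end{setup}

\begin{definition}
A \textbf{norm datum} consists of a line bundle $\LL$ on $B$ with sections $l$ of $\LL$ and $c$ of $\LL^2(-2)$. Its \textbf{discriminant} is $h=l^2-\Delta c$. The associated conic bundle $Q(l,c)\to B$ is the zero scheme of
\[
q=x^2+sxy+t^2y^2-lyz-cz^2
\]
in the bundle of lines of $\LL(-1)\oplus\LL(-2)\oplus\OO$.
\end{definition}

The scheme $Q(l,c)$ is flat over $B$. The half-discriminant of $q$ is $-h$, so $Q(l,c)\to B$ is smooth wherever $h$ is invertible, in every characteristic.

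\begin{remark}[The norm equation]\label{rem:norm}
Put $\eta=x+\theta y$ and $\xi=lz+\delta\eta$. Since $\bar\delta=-\delta$ and $\eta-\bar\eta=\delta y$, we have $\xi\bar\xi=l^2z^2+\Delta lyz-\Delta\eta\bar\eta$. Hence
\begin{equation}\label{eq:norm}
hz^2-\xi\bar\xi=\Delta q .
\end{equation}
The linear map $(x,y,z)\mapsto(\xi,\bar\xi,z)$ has determinant $\delta^3$. The pullback of $Q(l,c)$ to $B'\times_BB^\circ$ is therefore the conic bundle $\xi\bar\xi=hz^2$.
\end{remark}

\begin{construction}[Products]\label{const:product}
The product of norm data $(l_1,c_1)$ and $(l_2,c_2)$ is
\[
l=l_1l_2,\qquad c=l_1^2c_2+l_2^2c_1-\Delta c_1c_2 .
\]
Its discriminant is $h=h_1h_2$.
\end{construction}

\begin{lemma}\label{lem:product}
Over the locus where $h_2$ is invertible, $Q(l,c)$ and $Q(l_1,c_1)$ are isomorphic \'etale locally on $B$.
\end{lemma}
\begin{proof}
On this locus $Q(l_2,c_2)$ is a smooth conic bundle, so \'etale locally it has a point $(\eta_2,1)$. By \eqref{eq:norm}, the element $\xi_2=l_2+\delta\eta_2$ has norm $h_2$, and so is invertible. The linear map
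\[
(\eta_1,z)\longmapsto(\eta,z),\qquad \eta=\xi_2\eta_1+l_1z\eta_2,
\]
is thus an isomorphism, and under it $\xi=\xi_1\xi_2$. Now \eqref{eq:norm} gives $\Delta q=\Delta h_2q_1$. Since $\Delta$ is not a zero divisor, $q=h_2q_1$.
\end{proof}

\subsection{Small resolutions over split crossings}

The next result makes no transversality assumption.

\begin{proposition}\label{prop:resolution}
Let $Q=Q(l,c)$, and suppose that $h=ab$ for sections $a,b$ of line bundles. Assume that:
\begin{enumerate}
\item $Q$ is smooth at all points lying over $\Delta=0$;
\item $a=0$ and $b=0$ define smooth relative divisors in $B^\circ$;
\item the set $\{a=b=0\}\cap B^\circ$ is the support of a closed subscheme $Z$ of $B$, over which $B'\to B$ has a section.
\end{enumerate}
Then there are a smooth proper algebraic space $X$ over $\Lambda$ and a morphism $X\to Q$ that is an isomorphism over $B\smallsetminus Z$. Each geometric fiber of $X$ is an integral threefold, birational to the corresponding fiber of $Q$.
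\end{proposition}
\begin{proof}
By (3), the \'etale double cover $B'\times_BZ$ is a disjoint union $Z'\sqcup Z''$ of two copies of $Z$. Set
\[
U=(B'\times_BB^\circ)\smallsetminus Z''.
\]
The map $U\to B^\circ$ is \'etale and surjective. By Remark~\ref{rem:norm}, $Q_U$ has the equation $\xi\bar\xi=abz^2$. Let $X_U$ be its blow-up along the ideal $I=(\xi,b)$. We study it locally on $U$, with all line bundles trivialized.

Where $\xi$ or $\bar\xi$ is invertible, $Q_U$ is smooth over $U$, and $I$ equals $(1)$ or $(b)$ respectively. The remaining points lie in the chart $z=1$. In that chart $I=(\xi)$ where $a$ is invertible, and $I=(1)$ where $b$ is invertible. Hence $X_U\to Q_U$ is an isomorphism over $U\smallsetminus Z'$.

Over $z=1$, the blow-up has the two charts
\begin{equation}\label{eq:charts}
\begin{aligned}
\{\lambda\bar\xi=a\}&\subset U\times\A^2_{\lambda,\bar\xi}, &&\text{with }\xi=\lambda b,\\
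\{\lambda'\xi=b\}&\subset U\times\A^2_{\lambda',\xi}, &&\text{with }\bar\xi=\lambda'a.
\end{aligned}
\end{equation}
Both are smooth by (2). So $X_U$ is smooth, and its formation commutes with base change on $\Lambda$.

The schemes $U$ and $B\smallsetminus Z$ form an \'etale cover of $B$. The product $U\times_BU$ is the disjoint union of the diagonal and a scheme lying over $B\smallsetminus Z$. Over the latter, both pullbacks of $X_U$ are canonically the pullback of $Q$. Thus $X_U$ and $Q|_{B\smallsetminus Z}$ form a descent datum. \'Etale descent for algebraic spaces is effective, and gives $X\to Q$. Properness over $B$ and smoothness can be checked on the cover, and over $\Delta=0$ smoothness is hypothesis (1).

A geometric fiber of $Q$ over $\Lambda$ is flat over the corresponding fiber of $B$, with a smooth conic as generic fiber, and so is integral. By \eqref{eq:charts}, the preimage of $B\smallsetminus Z$ is dense in each fiber of $X$. This proves the last assertion.
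\end{proof}

\section{The families over the integers}\label{sec:families}

We now choose norm data to which Proposition~\ref{prop:resolution} applies.

\subsection{The equations}

\begin{construction}\label{const:family}
Fix $n\geqslant1$, and take $\Lambda=\Z[k,m_0,\dots,m_{n-1}]$. In the chart $t=1$, define
\[
m=s^n+m_{n-1}s^{n-1}+\dots+m_0,\qquad
R=1+s\Delta m+\Delta^2m^2,\qquad
G=1+\Delta^2(s-2)(s-k)R^2 .
\]
The polynomial $R$ is monic of degree $r=2n+4$, and $G$ is monic of degree $2r+6$. The same letters denote their homogenizations. Set
\[
f=v^2-\Delta\,t(s-kt)u^2,\qquad b=Gu+t^{r+2}\Delta Rv,\qquad g=ub .
\]
Then $f$ and $g$ are the discriminants of the norm data
\begin{align*}
l_1&=v, & c_1&=t(s-kt)u^2,\\
l_2&=t^{r+3}u, & c_2&=-uR\bigl(t^{r+2}v+\Delta(s-2t)(s-kt)Ru\bigr).
\end{align*}
Let $Q_1$ and $Q_2$ be their conic bundles, and let $Q$ be the conic bundle of their product. The discriminant of $Q$ is $fg=ab$, where $a=uf$.
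\end{construction}

\begin{theorem}\label{thm:smooth}
The conic bundle $Q$ satisfies the hypotheses of \emph{Proposition~\ref{prop:resolution}}. It therefore gives a smooth proper morphism $\XX_n\to\A^{n+1}_\Z$ whose geometric fibers are integral threefolds.
\end{theorem}

The three lemmas below verify the three hypotheses in order.

\subsection{Verification of the hypotheses}

\begin{lemma}
The scheme $Q$ is smooth at all points lying over $\Delta=0$.
\end{lemma}
\begin{proof}
At such a point we may take $t=1$. There $f=v^2$ and $g=u^2$, so one of $f,g$ is invertible. By Lemma~\ref{lem:product}, it suffices to prove the assertion for $Q_1$ and $Q_2$.

The map $Q_1\to B$ is smooth where $f\neq0$, so we may assume that $v=0$ at the point, and take $u=1$. The equation is
\[
x^2+sxy+y^2-vyz-(s-k)z^2=0 .
\]
Its derivatives in $v$ and $s$ are $-yz$ and $xy-z^2$. If both vanish, then $z^3=xyz=0$. Hence $z=xy=x^2+y^2=0$, which forces $x=y=z=0$. This is impossible.

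For $Q_2$ we may likewise assume that $u=0$ at the point, and take $v=1$. The equation is
\[
x^2+sxy+y^2-uyz+uR\bigl(1+\Delta(s-2)(s-k)Ru\bigr)z^2=0 .
\]
At our point $R=1$, so its derivatives in $s$ and $u$ are $xy$ and $z^2-yz$. If the first vanishes, the equation gives $x=y=0$. The second is then non-zero.
\end{proof}

Write $E$, $D_0$ and $D_1$ for the divisors $f=0$, $u=0$ and $b=0$.

\begin{lemma}
The equations $a=0$ and $b=0$ define smooth relative divisors in $B^\circ$.
\end{lemma}
\begin{proof}
The forms $G$ and $t^{r+2}\Delta R$ have no common zero, because $G$ is monic and $G\equiv1$ modulo $\Delta R$ in the chart $t=1$. Thus $D_1$, like $D_0$, is a section of $B\to\PP^1_\Lambda$.

The divisor $a=0$ is the disjoint union of $D_0$ and $E$, so it remains to treat $E\cap B^\circ$. There we may take $u=1$. At $t=0$, in the chart $s=1$, we have $\partial f/\partial t=-1$. In the chart $t=1$, suppose that $\partial f/\partial v=2v$ vanishes at a point of $E\cap B^\circ$. Then $2\Delta(s-k)=2v^2=0$, so $2(s-k)=0$. It follows that $\partial f/\partial s=-2s(s-k)-\Delta=-\Delta\neq0$.
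\end{proof}

\begin{lemma}\label{lem:split}
The set $\{a=b=0\}\cap B^\circ$ is the support of the disjoint union of the closed subschemes
\[
Z_1=\{f=b=0\},\qquad Z_2=\{u=R=0\},\qquad Z_3=\{u=t=0\}
\]
of $B$. The cover $B'\to B$ has a section over each $Z_i$.
\end{lemma}
\begin{proof}
If $f=0$ and $t\Delta=0$, then $v=0$ and $b=Gu\neq0$. So $Z_1$ lies in $B^\circ$ and in the chart $t=u=1$. Next, $D_0\cap D_1$ is the set $u=t\Delta R=0$, and no two of $t,\Delta,R$ vanish simultaneously. This gives the first assertion.

A section of $B'$ is a root of $\theta^2-s\theta+t^2$. Over $Z_3$, take $\theta=0$. Over $Z_2$, where $t=1$, take $\theta=-\Delta m$; this is a root by the definition of $R$.

For $Z_1$, work in the chart $t=u=1$ and put $\mu=(s-2)Rv$. Then
\begin{equation}\label{eq:key}
1+(s+2)\mu(\mu+1)=1+\Delta Rv+\Delta(s-2)R^2v^2=b+\Delta(s-2)R^2f .
\end{equation}
The left side therefore vanishes on $Z_1$. In particular, $\mu$ is invertible there. For $\theta=-(\mu+1)/\mu$ we obtain
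\[
\mu^2(\theta^2-s\theta+1)=(\mu+1)^2+s\mu(\mu+1)+\mu^2=1+(s+2)\mu(\mu+1)=0 . \qedhere
\]
\end{proof}

This completes the proof of Theorem~\ref{thm:smooth}.

\section{Rigidity of Ch\^atelet pencils}\label{sec:rigidity}

This section proves Theorem~\ref{introthm:rigid}. It does not depend on the two previous ones.

\subsection{The \texorpdfstring{$j$}{j}-invariant}

Let $F$ be a field of characteristic zero. A reduced divisor of degree four on a smooth curve of genus zero over $F$ has a $j$-invariant in $F$, that of the geometric double cover branched along it. Let $V$ be a surface with a Mori fibration over such a curve. It has $8-K_V^2$ singular geometric fibers, and they lie exactly over the points where the Brauer class of the generic conic ramifies. If $K_V^2=4$, the \textbf{$j$-invariant} of the fibration is that of these four points.

\begin{proposition}[Iskovskikh]\label{prop:isk}
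Let $V\to\PP^1_F$ be a two-dimensional Mori fiber space with $K_V^2=4$. Every Mori fiber space over $F$ that is $F$-birational to $V$ is a conic bundle with four singular geometric fibers and the same $j$-invariant.
\end{proposition}
\begin{proof}
By \cite[Theorems 2.5 and 2.6]{Isk96}, birational maps between geometrically rational Mori fiber surfaces factor into links, and only two kinds of link start from a conic bundle with $K^2=4$. The first is an elementary transformation over the same base. It preserves the generic conic, and hence the four points. In the second, the surface is a quartic del Pezzo surface, and the fibration with fiber class $\ell_1$ is replaced by the one with fiber class $\ell_2=-K-\ell_1$.

In the second case, the two fibrations define, over $\bar F$, a morphism to $\PP^1\times\PP^1$. It is finite because $\ell_1+\ell_2$ is ample, and it has degree $\ell_1\cdot\ell_2=2$. Its branch curve $\Gamma$ is smooth of bidegree $(2,2)$. The singular fibers of each fibration lie over the branch points of the corresponding projection $\Gamma\to\PP^1$. Both $j$-invariants therefore equal $j(\Gamma)$.
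\end{proof}

\begin{definition}
Let $\KK$ be the function field of a complex threefold. A \textbf{Ch\^atelet pencil} is an element $s\in\KK\smallsetminus\C$ such that $\KK$ is the function field, over $F=\C(s)$, of a geometrically integral surface $V$ as in Proposition~\ref{prop:isk}. By that proposition, the invariant $j\in\C(s)$ does not depend on the choice of $V$. The \textbf{degree} of the pencil is the degree of the rational function $j$.
\end{definition}

\begin{setup}
For the rest of the section, fix $\KK$ and a Ch\^atelet pencil $s$ of degree $d>0$. Put
\[
e=\frac d6-4 .
\]
The field $\C(s)$ is algebraically closed in $\KK$. Any model of $\KK$ is birational to a conic bundle over a rational surface, and so is rationally connected. Mori fiber spaces $Y\to S$ will come with an identification $\C(Y)=\KK$. We call one \textbf{adapted} if $\dim S=2$ and $s\in\C(S)$.
\end{setup}

\begin{remark}\label{rem:exists}
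Adapted Mori fiber spaces exist. The map $V\to\PP^1_F$ extends to a morphism from a smooth projective model of $\KK$ to $\PP^1\times\PP^1$, and it suffices to run the minimal model program over $\PP^1\times\PP^1$.
\end{remark}

\subsection{A lower bound for the ramification divisor}

Let $Y\to S$ be adapted, and let $\alpha\in\Br(\C(S))$ be the class of its generic conic. On any normal projective surface $\Sigma$ with function field $\C(S)$, let $C_\Sigma$ be the sum of the prime divisors along which $\alpha$ ramifies. Let $\Phi_\Sigma$ be the closure of a general fiber of $s$.

\begin{proposition}\label{prop:moduli}
The divisor $2K_\Sigma+C_\Sigma-e\Phi_\Sigma$ is $\Q$-linearly equivalent to an effective $\Q$-divisor. If $\Sigma$ is smooth and $s\colon\Sigma\to\PP^1$ is a morphism, then $(2K_\Sigma+C_\Sigma)\cdot\Phi_\Sigma=0$.
\end{proposition}
\begin{proof}
The first assertion is preserved by birational pushforward. We may therefore assume that $\Sigma$ is smooth and that $s$ is a morphism.

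The generic fiber of $s$ is dominated by $V$, so it has genus zero, and it is $\PP^1_F$ by Tsen's theorem. A relatively minimal model of the generic conic of $Y\to S$ over this curve is a Mori fiber space birational to $V$. By Proposition~\ref{prop:isk}, the horizontal part $C^h$ of $C_\Sigma$ has degree four and invariant $j$. Since $K_\Sigma\cdot\Phi_\Sigma=-2$, the second assertion follows.

Choose a coordinate $w$ on $\PP^1_F$ and a binary quartic $P$ that cuts out $C^h$. Write $P(w)=P(w,1)$. For a non-constant $\epsilon\in F$, consider the rational $12$-canonical form
\[
\omega_\epsilon=\frac{\disc(P)}{P(w)^6}\,(d\epsilon\wedge dw)^{\otimes12}.
\]
The discriminant has degree $6$ and weight $12$. Hence $\omega_\epsilon$ is unchanged if we rescale $P$ or change $w$ by a M\"obius transformation, even over a finite extension of $F$. The horizontal part of its divisor is $-6C^h$.

Let $D\subset\Sigma$ be a component of a fiber, let $\nu=\ord_D$, and let $\epsilon$ be a local parameter at $s(D)\in\PP^1$. We claim that
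\begin{equation}\label{eq:vertical}
\ord_D\omega_\epsilon\geqslant\max\{0,-\nu(j)\}.
\end{equation}
Choose a finite extension $F'/F$ that splits $P$. Choose a prime divisor $D'$ over $D$ in the normalization of $\Sigma$ in $F'(w)$, and let $i$ be its ramification index. Extend $\nu$ as $\ord_{D'}/i$. For a rational $2$-form $\omega$, put
\[
A(\omega)=(\ord_{D'}\omega+1)/i .
\]
By the Hurwitz formula, $A(\omega)=\ord_D\omega+1$ when $\omega$ comes from $\Sigma$. Moreover $A(d\log\varphi_1\wedge d\log\varphi_2)\geqslant0$ for all non-zero functions $\varphi_1,\varphi_2$.

Over $F'$ we can choose $w$ so that $P(w)=w(w-1)(w-\lambda)$. By ordering the four points suitably, we can also arrange that $\nu(\lambda)\geqslant0$ and $\nu(\lambda-1)=0$. We have $\disc(P)=\lambda^2(\lambda-1)^2$ and $j=256(\lambda^2-\lambda+1)^3/\disc(P)$, so
\[
\nu(\disc P)=2\nu(\lambda)=\max\{0,-\nu(j)\}.
\]
Let $N$ be the largest of $\nu(w)$, $\nu(w-1)$ and $\nu(w-\lambda)$. For $\gamma\in F'$ we have $d\epsilon\wedge dw=d\epsilon\wedge d(w-\gamma)$, and therefore
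\[
A(d\epsilon\wedge dw)\geqslant\nu(\epsilon)+N\geqslant1+N .
\]
We also have $\nu(P(w))\leqslant 2N$. Indeed, if $\nu(w)<0$, then $\nu(P(w))=3N$ with $N<0$. If $\nu(w)\geqslant0$, then one of $\nu(w)$ and $\nu(w-1)$ is zero. Thus
\[
\ord_D\omega_\epsilon+12=\nu(\disc P)-6\nu(P(w))+12A(d\epsilon\wedge dw)\geqslant\nu(\disc P)+12,
\]
which is \eqref{eq:vertical}.

Since $\omega_s=(ds/d\epsilon)^{12}\omega_\epsilon$, we conclude that
\[
\divi(\omega_s)+6C^h\geqslant s^*\bigl(12\divi(ds)+j^*\infty\bigr).
\]
The right side is linearly equivalent to $(d-24)\Phi_\Sigma$. Dividing by $6$ proves the first assertion.
\end{proof}

\subsection{Sarkisov links}

\begin{theorem}\label{thm:rigidity}
If $d>132$, then every Mori fiber space with function field $\KK$ is adapted.
\end{theorem}

We recall the two results on threefolds that the proof uses.

\begin{remark}[Links, and bases of conic bundles]\label{rem:links}
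By Corti's theorem \cite{Cor95}, a birational map between three-dimensional Mori fiber spaces is a composition of isomorphisms of Mori fiber spaces and of Sarkisov links. A link from $\pi\colon Y\to S$ to $Y'\to S'$ takes place over a normal variety $T$, with contractions $S\to T\leftarrow S'$. For links of type I and II, $T=S$. For links of type III and IV, $\rho(Y/T)=2$, and there is a sequence of log flips $Y\dashrightarrow Y^+$ over $T$, followed by a $K$-negative extremal contraction $\psi\colon Y^+\to W$ over $T$ other than $\pi$. In type III, $\psi$ is divisorial and $W=Y'$. In type IV, $\psi$ is the fibration $Y'\to S'$.

By a theorem of Mori and Prokhorov \cite[Theorem 1.2.7]{MP08}, if $Y\to S$ is a three-dimensional Mori fiber space with $\dim S=2$, then $S$ has only Du Val singularities.
\end{remark}

\begin{lemma}[Sarkisov's inequality]\label{lem:sarkisov}
Consider a link from an adapted $\pi\colon Y\to S$ with $\dim T\leqslant1$. Let $L\subset S$ be a general fiber of $S\to T$ if $\dim T=1$, and a general member of a very ample linear system if $T$ is a point. Then $(4K_S+C_S)\cdot L\leqslant0$.
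\end{lemma}
\begin{proof}
The link has type III or IV. Let $H_1$ be the pullback to $Y$ of a very ample divisor on $S$. Let $H_2$ be the transform on $Y$ of the pullback to $Y^+$ of a very ample divisor on $W$. Neither linear system has a fixed component. Their ample models over $T$ are $S$ and $W$, which are different. So $H_1$ and $H_2$ form a basis of $N^1(Y/T)$, and we can write
\[
-K_Y\equiv_T a_1H_1+a_2H_2 .
\]
A general fiber of $\pi$ has degree zero on $H_1$, non-negative degree on $H_2$, and positive degree on $-K_Y$. Hence $a_2>0$. The curves contracted by $\psi$ sweep out at least a divisor. A general one has degree zero on the transform of $H_2$, non-negative degree on the transform of $H_1$, and positive degree on $-K_{Y^+}$. Hence $a_1>0$.

The curve $L$ is smooth and avoids the singular points of $S$. Since $Y$ has isolated singularities, the surface $Y_L=\pi^{-1}(L)$ is smooth by Bertini's theorem. It contains no base curve of $|H_2|$. Thus $H_1$ and $H_2$ are nef on $Y_L$, and so is $-K_Y$.

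Now $Y_L\to L$ is a conic bundle. Let $N$ be its number of singular fibers. The curve $L$ meets $C_S$ transversally, and the fibers over these intersection points are singular, so $N\geqslant C_S\cdot L$. We have
\[
K_{Y_L}^2=8(1-g(L))-N=-4(K_S+L)\cdot L-N .
\]
By adjunction $K_Y|_{Y_L}=K_{Y_L}-\pi^*(L|_L)$. Therefore
\[
0\leqslant(K_Y|_{Y_L})^2=K_{Y_L}^2+4L^2=-4K_S\cdot L-N\leqslant-(4K_S+C_S)\cdot L . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
The hypothesis says that $e>18$. By Remarks~\ref{rem:exists} and~\ref{rem:links}, it suffices to show that a link from an adapted $Y\to S$ ends at an adapted $Y'\to S'$. If $\dim T=2$, then $\C(S')=\C(T)=\C(S)$, and we are done.

Suppose that $T$ is a point. Then $S$ is a rational surface with Du Val singularities and Picard number one. So $-K_S$ is an ample Cartier divisor. Also $K_S^2\leqslant9$, as one sees on the minimal resolution. Proposition~\ref{prop:moduli} gives
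\[
(4K_S+C_S)\cdot(-K_S)\geqslant e\,\Phi_S\cdot(-K_S)-2K_S^2\geqslant e-18>0 .
\]
This contradicts Lemma~\ref{lem:sarkisov}.

Suppose that $\dim T=1$, and let $L$ be a general fiber of $S\to T$. It is nef and Cartier, and $K_S\cdot L\geqslant-2$. If $s$ were non-constant on $L$, we would have $\Phi_S\cdot L\geqslant1$. Proposition~\ref{prop:moduli} would then give $(4K_S+C_S)\cdot L\geqslant e-4>0$, again contradicting Lemma~\ref{lem:sarkisov}. So $s\in\C(T)$. Since $F=\C(s)$ is algebraically closed in $\KK$, it follows that $\C(T)=F$.

Pass to generic fibers over $T$. The surface $Y'_F$ is smooth and $F$-birational to $V$. Its divisors extend to $\Q$-Cartier divisors on $Y'$, so $Y'_F\to S'_F$ is a Mori fiber space over $F$. By Proposition~\ref{prop:isk}, $S'_F$ is a curve. Thus $\dim S'=2$ and $s\in\C(S')$.
\end{proof}

\begin{corollary}\label{cor:invariant}
Let $s$ and $s'$ be Ch\^atelet pencils in $\KK$, both of degree greater than $132$. Then $\C(s)=\C(s')$, and the two $j$-invariants are the same element of this field.
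\end{corollary}
\begin{proof}
By Theorem~\ref{thm:rigidity}, there is a Mori fiber space $Y\to S$ adapted to both. Choose a smooth projective model $\Sigma$ of $S$ on which $s$ and $s'$ are morphisms, with general fibers $\Phi$ and $\Phi'$. Applying Proposition~\ref{prop:moduli} to both pencils, we get
\[
0=(2K_\Sigma+C_\Sigma)\cdot\Phi'\geqslant e\,\Phi\cdot\Phi' .
\]
So $\Phi\cdot\Phi'=0$, and $s,s'$ are algebraically dependent. Both $\C(s)$ and $\C(s')$ are algebraically closed in $\KK$, so they coincide. The last assertion follows from Proposition~\ref{prop:isk}.
\end{proof}

\section{Birational types over the integers}

We finish by applying \S\ref{sec:rigidity} to the complex fibers of $\XX_n$. Write $X_{k,m}$ for the fiber attached to $k\in\C$ and a monic polynomial $m\in\C[s]$ of degree $n$. We keep the notation of Construction~\ref{const:family}, in the chart $t=u=1$.

\subsection{Infinitely many classes in one family}

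\begin{lemma}\label{lem:j}
The function $s$ is a Ch\^atelet pencil on $X_{k,m}$, of degree $24n+84$. Its invariant is
\[
j=\frac{64(\tau+3)^3}{(\tau-1)^2},\qquad\text{where}\quad \tau=\frac{G^2}{\Delta^3(s-k)R^2}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:norm}, the generic conic has class $(\Delta,fb)\in\Br(F(v))$. Here $f=v^2-D$ with $D=\Delta(s-k)$, and $b=\Delta R(v-\beta)$ with $\beta=-G/(\Delta R)$. None of $\Delta$, $D$ and $\Delta D$ is a square in $F$. So $f$ is irreducible, and $\Delta$ is a non-square in both $F$ and $F(\sqrt D)$. The class therefore ramifies exactly at the four geometric points $\infty$, $\beta$ and $\pm\sqrt D$. Hence $s$ is a Ch\^atelet pencil.

The curve $y^2=(v-\beta)(v^2-D)$ has invariant
\[
j=\frac{256(\beta^2+3D)^3}{4D(\beta^2-D)^2},
\]
which is the stated expression with $\tau=\beta^2/D$. The fraction defining $\tau$ is in lowest terms, because $G=1$ at every zero of its denominator. Thus $\deg\tau=4r+12$, and $\deg j=12r+36=24n+84$.
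\end{proof}

\begin{theorem}\label{thm:distinct}
For $n\geqslant3$, the family $\XX_n$ has properties \emph{(1)--(3)} of \emph{Theorem~\ref{introthm:finite}}.
\end{theorem}
\begin{proof}
The degree in Lemma~\ref{lem:j} is at least $156$, so Theorem~\ref{thm:rigidity} applies. The fibers are birational to conic bundles over a rational surface, and hence are rationally connected. They are irrational because the Mori fiber space $\PP^3\to\Spec\C$ is not adapted. This proves (1).

Suppose that $k\neq\pm2$. At a pole of $\tau$, the function $j$ has a pole of the same order. Its other poles have even order. So the poles of $j$ of odd order are
\[
2,\ -2,\ k,\ \infty,\qquad\text{of orders}\qquad 3,\ 3,\ 1+2\ord_kR,\ 2r+5 .
\]
The last of these orders is strictly the largest.

Let $X_{k',m'}$ be a fiber of $\XX_n$ that is birational to $X_{k,m}$, with $k'\neq\pm2$. By Corollary~\ref{cor:invariant}, there is a M\"obius transformation $\varphi$ with $j'\circ\varphi=j$. It fixes $\infty$ and carries $\{2,-2,k\}$ to $\{2,-2,k'\}$. It is determined by $\varphi^{-1}(2)$ and $\varphi^{-1}(-2)$, so for fixed $(k,m)$ there are at most six possibilities for $\varphi$. The function $\tau'\circ\varphi$ is a root of the cubic $64(T+3)^3-j(T-1)^2\in F[T]$. This leaves at most $18$ possibilities for $\tau'$.

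The denominator of $\tau'$ determines $k'$ and the monic polynomial $R'$. In turn, $\Delta m'$ is the only monic solution of $T^2+sT+1=R'$. This proves (2).

Finally, let $m=m'=s^n$, and let $k,k'\geqslant3$ be integers. Then $R(k)$ and $R(k')$ are positive, so the poles at $k$ and $k'$ are simple. Hence $\varphi$ preserves $\{2,-2\}$ and sends $k$ to $k'$. This gives $\varphi(s)=\pm s$, and so $k=k'$, proving (3).
\end{proof}

\subsection{Unboundedness}

\begin{theorem}\label{thm:unbounded}
Let $\mathcal Y\to M$ be a projective morphism of schemes of finite type over $\C$. There are only finitely many $n$ for which some complex fiber of $\XX_n$ is birational to a fiber of $\mathcal Y\to M$.
\end{theorem}
\begin{proof}
Suppose that there are points $p_i\in M(\C)$ with $\mathcal Y_{p_i}$ birational to a fiber of $\XX_{n_i}$, where $n_i\to\infty$. Replace $M$ by a minimal reduced closed subscheme that contains $p_i$ for infinitely many $i$, and discard the other indices. Then $M$ is integral, and each non-empty open subset contains all but finitely many $p_i$. We may therefore replace $M$ freely by a non-empty connected \'etale $M$-scheme, lifting the $p_i$.

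By resolution of singularities, we may assume that $\mathcal Y\to M$ is smooth with connected fibers. Rational connectedness is deformation invariant \cite[IV.3.11]{Kol96}, so the geometric generic fiber is birational to a Mori fiber space $\pi\colon Y\to S$. Choose a resolution $W\to Y$. Spread out $W\to Y\to S$ over $M$, with $W$ smooth and projective over $M$ and fiberwise birational to $\mathcal Y$.

After shrinking $M$, every closed fiber $Y_p\to S_p$ is a Mori fiber space. Normality, terminality, connectedness of fibers and relative ampleness of $-K$ all spread out. For the remaining conditions, note that the fibers of $W$ are rationally connected, so $H^1(\OO)=H^2(\OO)=0$ on them. Their Picard groups are therefore generated by the specializations of finitely many divisors on the geometric generic fiber. The pushforward to $Y$ of each of these divisors is $\Q$-Cartier, and is $\Q$-linearly equivalent to a multiple of $K_Y$ plus a pullback from $S$. These finitely many relations spread out. Hence $Y_p$ is $\Q$-factorial and $\rho(Y_p/S_p)=1$.

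By Theorem~\ref{thm:rigidity}, $Y_{p_i}\to S_{p_i}$ is adapted once $n_i\geqslant3$. In particular $\dim S=2$. Shrinking $M$ again, choose a simultaneous resolution $\Sigma$ of the surfaces $S_p$ and a relatively ample divisor $H$ on it. Choose also an effective relative divisor $\Gamma\subset\Sigma$ outside which the pullback of $\pi$ is a smooth conic bundle. Then $C_{\Sigma_{p_i}}\leqslant\Gamma_{p_i}$. Proposition~\ref{prop:moduli} and Lemma~\ref{lem:j} give
\[
(2K_{\Sigma_{p_i}}+\Gamma_{p_i})\cdot H\geqslant(4n_i+10)\,\Phi_{\Sigma_{p_i}}\cdot H\geqslant4n_i+10 .
\]
The left side does not depend on $i$. This is a contradiction.
\end{proof}

\begin{remark}[The fibers are not schemes]\label{rem:notscheme}
By \eqref{eq:charts}, the fiber of $X_{k,m}\to B_{\C}$ over a point of $E\cap D_1$ is a chain $\ell_1+\ell_2+\ell_3$ of rational curves, with $\ell_2$ exceptional. Along $D_1$, the two components of the general fiber specialize to $\ell_1$ and $\ell_2+\ell_3$. Along $E$, they specialize to $\ell_1+\ell_2$ and $\ell_3$. In both cases monodromy exchanges the two components, because $\Delta$ is a non-square on $D_1$ and on $E$. So $\ell_1\equiv\ell_2+\ell_3$ and $\ell_3\equiv\ell_1+\ell_2$, whence $\ell_2\equiv0$. On a smooth proper scheme this cannot happen: the complement of an affine open set that meets a curve is a divisor of positive degree on that curve.
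\end{remark}

\end{document}
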